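\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\V}{\mathbb V}
\newcommand{\bu}{\mathbf u}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

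\title{Supersonic flow past a bounded blunt body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In $\R^2$, we fix a bounded body $W$ with $C^2$ boundary, symmetric about the
direction of a uniform incoming flow. For every adiabatic exponent
$\gamma\in(1,3]$ and every Mach number $M_\infty>1$, we construct a global entropy
solution of the steady Euler system for irrotational flow in $\R^2\setminus W$
with the slip boundary condition. The body need not be convex or thin. The
solution equals the incoming flow outside a wedge, and its front is detached from
the body. The detached distance is not prescribed, and we bound it from above and
from below. At a foremost point of the front the horizontal velocity drops
discontinuously below the sonic speed, and the flow has a subsonic zone. The
solution is a vanishing viscosity limit. The proof allows stagnation, vacuum and
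unbounded flow angles.
\end{abstract}

\keywords{blunt body, bow shock, detached distance, irrotational flow, transonic
flow, vanishing viscosity, compensated compactness}
\subjclass[2020]{35M10, 35Q31, 76H05, 76J20, 76L05}
\maketitle

\section{The blunt body problem and its motivation}

Let $\gamma>1$. Steady irrotational flow of a polytropic gas in the plane, with
velocity $\bu=(u_1,u_2)$, speed $q=|\bu|\le1$ and density $\rho$, is governed by
\begin{equation}\label{euler}
\Div(\rho\bu)=0,\qquad \partial_{x_1}u_2-\partial_{x_2}u_1=0,\qquad
\rho=(1-q^2)^{\frac1{\gamma-1}}.
\end{equation}
The last equation is Bernoulli's law, in units in which the stagnation density
and the vacuum speed equal $1$. The Mach number $M$ and the sonic speed $q_*$ are
given by
\[
M^2=-\frac q\rho\frac{d\rho}{dq}=\frac{2q^2}{(\gamma-1)(1-q^2)},\qquad
q_*^2=\frac{\gamma-1}{\gamma+1}.
\]
The system is elliptic for $q<q_*$ and hyperbolic for $q>q_*$.

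\begin{definition}\label{def-body}
A \emph{blunt body} $W$ is the closure of a bounded domain whose boundary is a
$C^2$ Jordan curve symmetric about the $x_1$-axis. We set $\Om=\R^2\setminus W$,
and $\bn$ is the unit normal on $\partial W$ pointing into $W$. The upper half
$\Gamma$ of $\partial W$ is oriented from its left endpoint to its right endpoint.
Its tangent angle $\theta_W$ runs continuously from $\pi/2$ to $-\pi/2$. Finally,
$x_W=\min_Wx_1$, and $r_W>0$ is the radius of a disc in $W$ that touches the line
$x_1=x_W$.
\end{definition}

The basic example is the circular cylinder. This paper is about the following
problem.

\smallskip
\noindent\textbf{Problem I.} \emph{Given a blunt body $W$ and a supersonic
velocity $\bu_\infty=(q_\infty,0)$, $q_*<q_\infty<1$, find an entropy solution of
\eqref{euler} in $\Om$ that satisfies $\rho\bu\cdot\bn=0$ on $\partial W$ and
equals $\bu_\infty$ upstream of a front detached from $W$.}

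\medskip
\textbf{\emph{Motivation.}} Problem I is the classical setting of a bow shock
\cite{CF}. Behind the shock the equation changes type, further shocks and a vacuum
may form, and there is no explicit solution to perturb. Earlier rigorous work is
of two kinds.

The first kind treats the shock as a free boundary with purely subsonic flow behind
it. Chen, Christoforou and Jegdi\'c \cite{CCJ} did this in a bounded region ahead
of a sharp wedge. Bae and Xiang \cite{BX} constructed global detached shocks ahead
of an infinite blunted wedge. There the Mach number is large, the far field is the
strong oblique shock, and the detached distance is a prescribed parameter. Elling
\cite{E} recently obtained bow shocks of weak type at infinity for all Mach
numbers, ahead of infinite convex wedges that are constructed together with the
flow. These methods do not apply to a bounded body, past which the gas has to
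become supersonic again.

The second kind is the vanishing viscosity program of Morawetz \cite{M1,M2}. She
proved compactness of approximate solutions that stay away from stagnation and
vacuum and have bounded flow angles. Chen, Slemrod and Wang \cite{CSW} removed the
assumption on the vacuum for $\gamma<3$, and kept the other two. Chen, Giron and
Schulz \cite{CGS} obtained, for $\gamma=3$, global entropy solutions around an
obstacle in a supersonic stream. Their solutions are supersonic everywhere and
satisfy the wall condition only as an inequality, so they do not describe a bow
shock.

In this paper we solve Problem I in the class of weak entropy solutions, for every
blunt body, every supersonic speed and every $\gamma\in(1,3]$
(Theorem~\ref{main}). We know of no earlier existence theorem for supersonic flow
with the slip condition past a given bounded blunt body.

There are two main difficulties. First, only entropies that are regular at
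stagnation have controlled production, while the reduction of Young measures needs
singular and exponentially growing ones. We show that Tartar's relation passes
from the former to the latter by analytic continuation in the frequency. Second,
compactness alone does not keep the shock from escaping to upstream infinity,
since a subsonic region can transmit signals against the stream. We use the
velocity potential as a time variable. The corresponding entropy density is
negative at some subsonic states, but it becomes positive after we add finitely
many determinants of entropies, and the integrals of these are of higher order.

Several tools are borrowed. The viscosity is a variant of those in
\cite{M1,CSW}, and the basic entropy is due to Osher, Hafez and Whitlow
\cite{OHW}. The supersonic part of the reduction follows DiPerna \cite{D}, with a
three-term identity like that of \cite{LPS}. The continuation argument is in the
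spirit of the L\'evy--Raikov theorem on characteristic functions \cite{L}.
Quantitative div-curl estimates were used for conservation laws in \cite{GP}.

In Section \ref{s2}, we introduce the entropies and state the main theorem.
Section \ref{s3} contains the analysis of measures on the state space. In Section
\ref{s4}, we solve viscous problems in cut-off domains, let the viscosity vanish,
and prove estimates that are uniform in the cut-off. The cut-off is removed in
Section \ref{s5}. In Section \ref{s6}, we prove that the front is detached.

\section{Preliminaries and main theorem}\label{s2}

\subsection{Basic definitions}
We fix $\gamma\in(1,3]$, $q_\infty$ and $W$. The positive constants $c,C$ may
depend on these data. We write $\mathbf a^\perp=(-a_2,a_1)$ and
$\mathbf a\times\mathbf b=a_1b_2-a_2b_1$, the latter being bilinear on $\C^2$. Set
$\ell=\log q$ and
\[
\sigma=\int_{q_\infty}^q\frac{\rho\,dq}q,\qquad
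t=\int_{q_\infty}^q\frac{dq}{\rho q},\qquad
S=\sigma-\rho+\rho_\infty,\qquad a=\frac{dS}{dt}=\rho^2(1+M^2).
\]
As $q\to1$, we have $a=O((1-q)^{\frac{3-\gamma}{\gamma-1}})$ and
$t=O(1+(1-q)^{\frac{\gamma-2}{\gamma-1}})$, with a logarithm if $\gamma=2$. Hence
\begin{equation}\label{abound}
\sqrt a\,(1+t_+)\le C\quad\text{on }(0,1),\qquad \rho t\to0\quad\text{as }q\to1.
\end{equation}
This is the only use of the restriction $\gamma\le3$.

A \emph{weak solution} is a field $\bu=\nabla\vp$ in $\Om$ with $|\bu|\le1$ and
\[
\int_\Om\rho\bu\cdot\nabla\eta\,dx=0\qquad\text{for all }\eta\in C^1_c(\R^2).
\]
This includes the slip condition. A weak solution has a Lipschitz stream function
$\psi$ on $\R^2$, with $\nabla\psi=\rho\bu^\perp$ in $\Om$ and $\psi=0$ on $W$.

\subsection{Entropies}
A \emph{state} is a pair $V=(\theta,q)$ in $\V=\R\times(0,1]$, and its velocity is
$\bu=q(\cos\theta,\sin\theta)$. The angle is not reduced modulo $2\pi$. We set
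$\zeta=\ell+i\theta$ and $V_\infty=(0,q_\infty)$. Let $\hat\V=\V\cup\{\infty\}$ be
the one-point compactification, so that $V\to\infty$ means $|\zeta|\to\infty$.

An \emph{entropy} is a continuous map $Q:\V\to\C^2$, smooth for $q<1$, such that
\[
dQ=\alpha\,d\bu^\perp+\beta\,d(\rho\bu)
\]
for scalar functions $\alpha,\beta$, called its \emph{multipliers}. With
$g=\sigma+\rho-\rho_\infty$, two examples are
\begin{equation}\label{EF}
\begin{aligned}
E&=\bu-\bu_\infty-t\rho\bu-\theta\bu^\perp,&(\alpha,\beta)&=(-\theta,-t),\\
F&=g\bu^\perp-\theta\rho\bu-(\rho\bu-\rho_\infty\bu_\infty)^\perp,
&(\alpha,\beta)&=(g,-\theta).
\end{aligned}
\end{equation}
The inequality $\Div E\le0$ is the entropy condition of \cite{OHW}. Across a
classical shock at which $\theta$ jumps by less than $\pi$, it says that the gas
is compressed. The function
\[
e(\bu)=E\cdot\bu=qf(q)-\bu\cdot\bu_\infty,\qquad f(q)=q(1-t\rho),
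\]
depends only on the velocity. We have $f(0)=0$, $f(q_\infty)=q_\infty$ and
$f'=-t\rho(1-M^2)$. So there is a unique $q_\flat\in(0,q_*)$ with
$f(q_\flat)=q_\infty$, and $f>q_\infty$ on $(q_\flat,1]\setminus\{q_\infty\}$.
Also $f''(q_\infty)>0$, because $M_\infty>1$. Therefore
\begin{equation}\label{epos}
e>0\ \text{ if }q>q_\flat,\ \bu\ne\bu_\infty;\qquad
c|\bu-\bu_\infty|^2\le e\le C|\bu-\bu_\infty|^2\ \text{ near }\bu_\infty.
\end{equation}

The other entropies come from Chaplygin's equation. For $k\in\C$, we write it as
\begin{equation}\label{ode}
H_\ell=kJ,\qquad J_\ell=k(1-M^2)H-M^2J.
\end{equation}
Set $\K=\C\setminus\{-1,-2,\dots\}$.

\begin{lemma}\label{lem-ent}
\emph{(a)} Let $(H,J)$ solve \eqref{ode}, and set $X=(J+kH)/\rho$ and $Y=H+kJ$.
Then
\begin{equation}\label{sep}
Q=e^{ik\theta}(H\bu^\perp+iJ\bu)
\end{equation}
is an entropy with multipliers $(Ye^{ik\theta},iXe^{ik\theta})$, and
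\begin{equation}\label{XY}
X_t=kY,\qquad Y_t=k\rho^2(1-M^2)X.
\end{equation}
On $[q_*,1)$, the functions $H,J,\sqrt aX$ are bounded in terms of $|k|$ and
$(H,J)(q_*)$. Moreover, $J(1)=-kH(1)$.

\emph{(b)} For $k\in\K$, there is a solution $(H,J)=q^k(h_k,j_k)$ such that
$h_k,j_k$ are holomorphic in $k$ with values in $C[0,1]$, are real for real $k$,
and equal $1$ at $q=0$. Also $(h_0,j_0)=(1,\rho)$.
\end{lemma}

\begin{proof}
The multipliers and \eqref{XY} are found by differentiation. From
$(J/\rho)_\ell=k(1-M^2)H/\rho$ and $(1/\rho)_\ell=M^2/\rho$, we get
\begin{equation}\label{Jbound}
|J(q)|\le|J(q_*)|+|k|\max_{[q_*,q]}|H|\qquad\text{for }q\ge q_*.
\end{equation}
Gronwall's inequality then bounds $H$ and $J$, and $H$ is Lipschitz up to $q=1$.
By \eqref{XY}, $|X|\le C(1+t_+)$ there. So \eqref{abound} bounds $\sqrt aX$ and
gives $\rho X\to0$. For (b), take the hypergeometric series $h_k=\sum c_nq^{2n}$
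with $c_0=1$ and
\[
n(n+k)c_n=\Big[(n-1)\Big(n-1+k-\frac1{\gamma-1}\Big)
-\frac{k(k+1)}{2(\gamma-1)}\Big]c_{n-1},
\]
and set $j_k=h_k+qh_k'/k$. There is no pole at $k=0$, because $k$ divides $c_1$.
Part (a) controls these functions near $q=1$.
\end{proof}

Let $\cE$ be the complex span of all entropies \eqref{sep}. It is closed under
conjugation. It contains $\bu^\perp$ and $\rho\bu$ (take $k=0$), and it contains
the constant vectors (take $k=\pm1$, $H=1/q$, $J=-k/q$). The \emph{regular}
entropies are
\[
Q_k=e^{k\zeta}(h_k\bu^\perp+ij_k\bu),\qquad k\in\K.
\]
They are bounded for $k\ge0$. Let $\cE_0$ be the complex span of the entropies
$\int\chi(k)Q_k\,dk$ with $\chi\in C_c^\infty(0,\infty)$, and of their conjugates.
By the Riemann--Lebesgue lemma, any such integral with a bounded, compactly
supported weight on $[0,\infty)$ is continuous on $\hat\V$ and vanishes at
$\infty$.

Since $E$ is unbounded in $\theta$, we state the entropy condition for the bounded
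entropies
\[
E_L=-\frac1L\im\int_{e^{-2L}}^{e^{-L}}Q_k\,\frac{dk}{k^2},\qquad L\ge1.
\]

\begin{definition}[Entropy solution]\label{def-ent}
A weak solution $\bu$ is an \emph{entropy solution} if there is a measurable map
$V:\Om\to\hat\V$ with the following properties:
\begin{itemize}
\item[(i)] $V\neq\infty$ a.e.\ in $\{0<|\bu|<1\}$, and $V$ has velocity $\bu$
wherever $V\ne\infty$;
\item[(ii)] each $\Div E_L(V)$ is a finite measure in $\Om$, and the mass of its
positive part tends to $0$ as $L\to\infty$.
\end{itemize}
\end{definition}

\begin{remark}
Condition \emph{(ii)} is a renormalized form of $\Div E\le0$, and it implies this
inequality in any open set where $q\theta$ is finite a.e.\ and integrable (with
$q\theta=0$ at stagnation). Indeed, up to a multiple of $\rho\bu$, $E_L$ is an
average of the functions $-\im(Q_k-Q_0)/k$. These are bounded by $C(1+q|\theta|)$
and tend to $-\im\partial_kQ_k|_{k=0}$. By \eqref{XY}, the limit has multipliers
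$(-\theta,-t+\mathrm{const})$. So it differs from $E$ by a constant vector and a
multiple of $\rho\bu$.
\end{remark}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $1<\gamma\le3$ and $q_*<q_\infty<1$, and let $W$ be a blunt body.
\begin{itemize}
\item[(a)] \emph{(Existence)} There are an entropy solution $\bu=\nabla\vp$ in
$\Om$, with $\vp$ even in $x_2$, and positive constants $\kappa_0,D_0,C$ such that
\begin{itemize}
\item[(i)] $\bu=\bu_\infty$ a.e.\ outside the wedge
$\Lambda_0=\{x_1\ge\kappa_0|x_2|-D_0\}$;
\item[(ii)] $\displaystyle\int_{\Om\cap\{x_1<r\}}|\bu-\bu_\infty|^2dx\le Cr$ for
all $r\ge1$.
\end{itemize}
\item[(b)] \emph{(Detachment)} For this solution, let $X_0$ be the largest number
such that $\bu=\bu_\infty$ a.e.\ in $\Om\cap\{x_1<X_0\}$, and let $d_0=x_W-X_0$ be
the detached distance.
\begin{itemize}
\item[(iii)] With $m=\rho_\infty q_\infty/(\rho(q_*)q_*)\in(0,1)$, we have
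\[
r_W\Big(\frac1{\sqrt{1-m^2}}-1\Big)\le d_0\le x_W+D_0.
\]
\item[(iv)] There is a point $P_0$ on the line $x_1=X_0$ such that
\[
\operatorname*{ess\,liminf}_{x\to P_0}u_1(x)\le q_\flat<q_*<q_\infty.
\]
\item[(v)] $\operatorname{ess\,inf}_\Om|\bu|\le q_\flat$. In particular, the flow
is subsonic on a set of positive measure.
\end{itemize}
\end{itemize}
\end{theorem}

\begin{remark}
The bow shock is obtained in a weak sense. Properties \emph{(i)}, \emph{(iii)} and
\emph{(iv)} say that the disturbance begins at a positive finite distance ahead of
the body, and that it begins with a jump of finite size. We do not prove that the
front is a regular curve, that it approaches the Mach lines, or that the solution
is unique. A vacuum is not excluded.
\end{remark}

\section{Measures on the state space}\label{s3}

For $Q\in\C^2$, set
\[
[Q]=\frac1{2i}Q\times\overline Q=\frac14\big(|Q_1+iQ_2|^2-|Q_1-iQ_2|^2\big).
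\]
For the entropy \eqref{sep}, we have $[Q]=q^2|e^{ik\theta}|^2\re(H\bar J)$. In
particular,
\[
[Q_k]=q^2|e^{k\zeta}|^2\omega_k(q),\qquad\text{where }\omega_k=\re(h_k\bar j_k).
\]

\subsection{Continuation in the frequency}

\begin{lemma}\label{lem-pos}
Let $k_*\in\K$ with $\re k_*\le0$. There are $r>0$, $s_0,s_1,s_2\ge0$ and real
$c_0,c_1,c_2$ such that the discs $|k-k_*-s_j|\le4r$ lie in $\K$, and
\begin{equation}\label{poscomb}
\sum_{j=0}^2c_jq^{2s_j}\omega_{k+s_j}(q)\ge1\qquad
\text{for }0\le q\le1,\ |k-k_*|\le2r.
\end{equation}
If $k_*=0$, the $s_j$ can be taken to be dyadic rationals.
\end{lemma}

\begin{proof}
For imaginary $k$, \eqref{ode} shows that $\re(H\bar J)/\rho$ is constant, so
$\omega_k=\rho$. By Lemma \ref{lem-ent}, we have $\omega_k(0)=1$ and
$\omega_k(1)=-|h_k(1)|^2\re k$ for all $k\in\K$. The zeros of $k\mapsto h_k(1)$ are
isolated, since $h_0=1$. Take $s_0=0$, $s_1=-\re k_*$, and $s_2>s_1$ with
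$h_{k_*+s_2}(1)\ne0$. For large $N$, the function
$N\rho-q^{2(s_2-s_1)}\omega_{k_*+s_2}$ is positive on $[0,1]$. Multiply it by
$N'q^{2s_1}$ with $N'$ large, and add $\omega_{k_*}$. The sum is positive on
$[0,1]$. Scaling and continuity in $k$ give \eqref{poscomb}.
\end{proof}

\begin{proposition}\label{prop-cont}
Let $\mu$ be a finite positive measure on $\V$, and let $\cN$ be a compact subset
of $\R\times(q_*,1)$. Set $\|Q\|_*=\|Q\|_{L^1(\mu)}+\|Q\|_{C^2(\cN)}$. Let
$\mathcal B$ be a bilinear form on the entropies in $L^1(\mu)$, with
$|\mathcal B(Q,\tilde Q)|\le C\|Q\|_*\|\tilde Q\|_*$. Suppose that
\begin{equation}\label{rel}
\int Q\times\tilde Q\,d\mu=\mathcal B(Q,\tilde Q)
\end{equation}
for all $Q,\tilde Q\in\cE_0$. Then $\cE\subset L^2(\mu)$, and \eqref{rel} holds for
all $Q,\tilde Q\in\cE$.
\end{proposition}

\begin{proof}
The proof is divided into four steps.

\textbf{1.} We say that \eqref{rel} holds on a set $U\subset\K$ if it holds on the
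span of $Q_k$ and $\overline{Q_k}$, $k\in U$. Letting $\chi$ tend to a point mass,
we see that it holds on $[0,\infty)$. Define
\[
\cS=\{k\in\C:\ qe^{k\zeta}\in L^2(\mu)\}.
\]
This set is convex, contains $0$, and satisfies $\cS+[0,\infty)\subset\cS$. On the
connected set $\K\cap\operatorname{int}\cS$, the map $k\mapsto Q_k$ is holomorphic
with values in $L^2(\mu)\cap C^2(\cN)$. Hence, once we know that
$0\in\operatorname{int}\cS$, the identity theorem shows that \eqref{rel} holds on
$\K\cap\operatorname{int}\cS$.

\textbf{2.} \emph{Claim: Let $k_*,r,s_j$ be as in Lemma \ref{lem-pos}. Let
$k_0\in\cS$ with $|k_0-k_*|\le r$, and suppose that \eqref{rel} holds on the union
of the segments $k_0+s_j+[0,r]$. Then $k_0+rb\in\cS$ for $|b|\le1/4$.}

For a function $\Psi$, let
$B_n\Psi(z)=\sum_{p=0}^n\binom npz^p(1-z)^{n-p}\Psi(p/n)$ be its Bernstein
polynomial. If $\Psi$ is holomorphic for $|z|<3$ with values in a Banach space,
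then $B_n\Psi\to\Psi$ uniformly for $|z|\le1$. This is because $B_n(z^l)$ is a
convex combination of $z,\dots,z^l$ in which the coefficient of $z^l$ tends to
$1$. Set
\[
Q^n_j=\sum_{p=0}^n\binom npb^p(1-b)^{n-p}Q_{k_0+s_j+rp/n}.
\]
These entropies satisfy \eqref{rel}, and they converge in $C^2(\cN)$. Define
\[
\phi_n=(1-b+be^{r\zeta/n})^n,\qquad
z_n=\frac{be^{r\zeta/n}}{1-b+be^{r\zeta/n}}.
\]
Since $\re\zeta\le0$, each $\phi_n$ is bounded and $|z_n|\le1/2$. The quotient
$Q^n_j/(\phi_ne^{(k_0+s_j)\zeta})$ is the Bernstein polynomial of
$z\mapsto(h_k\bu^\perp+ij_k\bu)|_{k=k_0+s_j+rz}$, evaluated at $z_n$. Therefore,
uniformly on $\V$,
\[
Q^n_j=\phi_ne^{(k_0+s_j)\zeta}\big(h_k\bu^\perp+ij_k\bu+o(1)q\big),
\qquad k=k_0+s_j+rz_n.
\]
Let $f_n=q|\phi_ne^{k_0\zeta}|\in L^2(\mu)$. By \eqref{poscomb}, for large $n$ we
have $\sum_jc_j[Q^n_j]\ge f_n^2/2$ and $|Q^n_j|\le Cf_n$. So \eqref{rel} gives
\[
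\int f_n^2\,d\mu\le C\Big(1+\int f_n\,d\mu\Big)^2.
\]
The $f_n$ converge to $q|e^{(k_0+rb)\zeta}|$ locally uniformly on $\V$. For any
compact $A\subset\V$, it follows that
$\int f_n\,d\mu\le C_A+\mu(\V\setminus A)^{1/2}\|f_n\|_{L^2(\mu)}$. If $A$ is large
enough, the last term can be absorbed, so $\|f_n\|_{L^2(\mu)}$ is bounded. Fatou's
lemma proves the claim.

\textbf{3.} The claim with $k_0=k_*=0$ gives $0\in\operatorname{int}\cS$. By Step
1, the claim then applies to any $k_0\in\operatorname{int}\cS$ close to $k_*$. So
$\operatorname{int}\cS$ is both open and closed relative to the connected set
$\K\cap\{\re k\le0\}$. Hence $\cS=\C$, and \eqref{rel} holds on $\K$.

\textbf{4.} For $k\notin\mathbb Z$, the entropies $Q_k$ and
$\overline{Q_{-\bar k}}$ have the form \eqref{sep}, with $(H,J)$ asymptotic to
$q^k(1,1)$ and $q^{-k}(1,-1)$ as $q\to0$. They therefore span all entropies of
frequency $k$. For $k\in\mathbb Z$, we approximate by non-integer frequencies with
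the same data at $q_*$. The approximations are dominated by $Cq^{-C}e^{C|\theta|}$,
and this bound is in $L^2(\mu)$: by Step 3, all the functions $qe^{k\zeta}$ are.
\end{proof}

\subsection{Entropies of high frequency}
In this subsection, primes denote $d/d\sigma$. Then \eqref{ode} reads
\[
J=\rho H'/k,\qquad H''=k^2KH,\qquad K=(1-M^2)/\rho^2.
\]
The function $K$ is strictly decreasing, since $K_\ell=-(\gamma+1)M^4/\rho^2$. For
$q\ge q_*$, set $\lambda=\sqrt{-K}$ and $\nu=\int_{q_*}^q\lambda\,d\sigma$. The
Prandtl--Meyer function $\nu$ is strictly increasing and bounded.

\begin{lemma}\label{lem-sub}
For real $k\ge1$, let $Z_k$ be the entropy \eqref{sep} with $(H,J)(q_*)=(1,0)$,
and set $N_k=qH$. As $k\to\infty$, $J/H\to-\sqrt{1-M^2}$ at each $q<q_*$. For fixed
$q_1<q_*$ and large $k$, we have $N_k(q_1)\ge q_1$ and
\begin{align*}
&\partial_\ell\log N_k\le-ck,\quad -[Z_k]\ge cN_k^2,\quad|Z_k|\le2N_k
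&&\text{for }q\le q_1,\\
&|Z_k|\le CkN_k(q_1)&&\text{for }q\ge q_1.
\end{align*}
Also $\|Z_k\|_{C^2(\cN)}\le Ck^3$ for each compact $\cN\subset\R\times(q_*,1)$.
\end{lemma}

\begin{proof}
For $q\le q_*$, the function $y=-H'/(kH)$ solves $y'=k(y^2-K)$ and vanishes at
$q_*$. Hence $0\le y\le\sqrt K$, $y$ is decreasing, and the integral of $K-y^2$
over a bounded interval is $O(1/k)$. So $y\to\sqrt K$ pointwise. As $J/H=-\rho y$,
the statements for $q\le q_*$ follow. For $q>q_*$, the function
$H^2+(H')^2/(k\lambda)^2$ is nonincreasing and tends to $1$ as $q\to q_*$. Thus
$|H|\le1$, and $|J|\le k$ by \eqref{Jbound}. The derivatives are estimated from
\eqref{ode}.
\end{proof}

\begin{lemma}\label{lem-super}
For large $\kappa>0$, there are real entropies in $\cE$ of the form
\[
P^\pm_\kappa=e^{\pm\kappa\theta}(H\bu^\perp\mp J\bu),\qquad
\hat P_\kappa=e^{-\kappa\theta}(\hat H\bu^\perp+\hat J\bu)
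\]
with the following properties on $[q_*,1]$, as $\kappa\to\infty$:
\begin{itemize}
\item[(a)] $H$ and $J$ are positive and equal $e^{\kappa\nu+o(\kappa)}$, uniformly;
\item[(b)] $|\hat H|+|\hat J|\le e^{-\kappa\nu+o(\kappa)}$ uniformly, and
$\hat P_\kappa=0$ at $q=1$;
\item[(c)] $\hat P_{\kappa+1}\times\hat P_\kappa
=e^{-(2\kappa+1)\theta}\rho q^2D_\kappa(q)$, where $D_\kappa\ge0$ is nonincreasing,
and $D_\kappa(q)\ge e^{-2\kappa\nu(q)-o(\kappa)}$ for each fixed $q<1$.
\end{itemize}
\end{lemma}

\begin{proof}
These are the entropies \eqref{sep} with $k=\mp i\kappa$. The equations become
$H''=\kappa^2\lambda^2H$ and $J=\rho H'/\kappa$, and the same for
$(\hat H,\hat J)$.

\textbf{1.} Take $H=J=1$ at $q_*$. The function $y=H'/(\kappa H)$ solves
$y'=\kappa(\lambda^2-y^2)$. So $0<y\le\max\{\lambda,1/\rho(q_*)\}$, and
$y\to\lambda$ pointwise in $(q_*,1)$. Dominated convergence gives (a) for $H$. The
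ratio $z=J/H$ solves
\[
z_\ell=\kappa(M^2-1)-M^2z-\kappa z^2,\qquad z(q_*)=1.
\]
Hence $z\le\kappa$. Where $M^2\le2$, we have $(1/z)_\ell\le2/z+\kappa$. Where
$M^2\ge2$, we have $z_\ell>0$ whenever $z\le1/2$. So $z\ge c/\kappa$, and (a)
follows.

\textbf{2.} Set $\hat H=H\int_\sigma^{\sigma(1)}H^{-2}d\sigma$. It is positive,
convex and tends to $0$ at $q=1$. So it is decreasing, and
$\hat H+|\hat H'|\le C/H$. This gives (b). By (a), we also have
$\hat H=e^{-\kappa\nu+o(\kappa)}$ at each $q<1$.

The function $y_\kappa=-\hat H'/(\kappa\hat H)$ solves
$y_\kappa'=\kappa(y_\kappa^2-\lambda^2)$. If $y_\kappa<\lambda$ at some point, then
$y_\kappa$ decreases from there on, and $\hat H$ cannot reach $0$. Thus
$y_\kappa\ge\lambda$ and $y_\kappa$ is increasing. Since its integrals converge to
those of $\lambda$, we get $y_\kappa\to\lambda$ pointwise in $(q_*,1)$.

A computation gives
$D_\kappa=\hat H_\kappa\hat H_{\kappa+1}(y_\kappa-y_{\kappa+1})$, $D_\kappa(1)=0$
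and
\[
-D_\kappa'=\hat H_\kappa\hat H_{\kappa+1}(y_\kappa y_{\kappa+1}-\lambda^2)\ge0.
\]
So $D_\kappa\ge0$, that is, $y_\kappa\ge y_{\kappa+1}$. Consequently
$-D_\kappa'\ge\hat H_\kappa\hat H_{\kappa+1}y_{\kappa+1}'/(\kappa+1)$. For
$q<q_2<q_3<1$, this yields
\[
D_\kappa(q)\ge(\hat H_\kappa\hat H_{\kappa+1})(q_3)\,
\frac{y_{\kappa+1}(q_3)-y_{\kappa+1}(q_2)}{\kappa+1}
=e^{-2\kappa\nu(q_3)-o(\kappa)}.
\]
Since $q_3$ can be taken arbitrarily close to $q$, (c) follows.
\end{proof}

\subsection{Reduction and coercivity}
We write $\av Q=\int Q\,d\mu$.

\begin{proposition}\label{prop-dirac}
Let $\mu$ be a finite positive measure on $\V$ such that
\begin{equation}\label{tartar}
\av{Q\times\tilde Q}=\av Q\times\av{\tilde Q}
\end{equation}
for all $Q,\tilde Q\in\cE_0$. Then $\mu$ is zero or a unit point mass.
\end{proposition}

\begin{proof}
By Proposition \ref{prop-cont} with $\cN=\emptyset$, \eqref{tartar} holds on $\cE$.
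The constant vectors give $\mu(\V)=\mu(\V)^2$, so we may assume that $\mu(\V)=1$.
Let $q_0$ be the infimum of $q$ on the support of $\mu$.

\emph{Case 1. $q_0<q_*$.} Fix $q_1\in(q_0,q_*)$, and set
$I_k=\int_{q\le q_1}N_k^2\,d\mu$. By Lemma \ref{lem-sub}, we have
$kN_k(q_2)=o(I_k^{1/2})$ for each $q_2\in(q_0,q_1]$. The relation
$\av{[Z_k]}=[\av{Z_k}]$ then gives, for large $k$,
\begin{equation}\label{atom}
cI_k^{1/2}\le|\av{Z_k}|\le2\mu(\{q\le q_2\})^{1/2}I_k^{1/2}+o(I_k^{1/2}),
\end{equation}
with $c$ independent of $q_2$. Letting $q_2\to q_0$, we find that $q_0>0$ and that
the line $q=q_0$ has positive mass. Set
$\mathbf r=q_0^{-1}(\bu^\perp-i\sqrt{1-M^2}\,\bu)$ on this line and $\mathbf r=0$
elsewhere. Then
\[
Z_k/N_k(q_0)-e^{ik\theta}\mathbf r\to0\qquad\text{in }L^2(\mu),
\]
and \eqref{atom} shows that $|\av{e^{ik\theta}\mathbf r}|\ge c$ for large $k$. By
Wiener's theorem, the Fourier transform of a finite measure without atoms has mean
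square zero. So $\mu$ has an atom $V_0=(\theta_0,q_0)$.

For real $P\in\cE$, \eqref{tartar} gives
$\av{e^{ik(\theta-\theta_0)}\mathbf r\times(P-\av P)}\to0$. Averaging in $k$, we
obtain $\mathbf r(V_0)\times(P(V_0)-\av P)=0$. The real and imaginary parts of
$\mathbf r(V_0)$ are independent, so $\av P=P(V_0)$. We apply this to the real and
imaginary parts of $Z_k$ and get
$\av{e^{ik(\theta-\theta_0)}\mathbf r}\to\mathbf r(V_0)$. Averaging once more gives
$\mu(\{V_0\})=1$.

\emph{Case 2. $q_0=1$.} At $q=1$, we have
$Q_k=h_k(1)e^{ik\theta}(\bu^\perp-ik\bu)$. Set $v(k)=1-|\av{e^{ik\theta}}|^2$. The
relation $\av{[Q_k]}=[\av{Q_k}]$ reads
\[
(k-1)^2v(k+1)=(k+1)^2v(k-1).
\]
This holds for all $k>1$ with $h_k(1)\neq0$, hence for all $k>1$. So $v(k)/k^2$ is
$2$-periodic on $(0,\infty)$ and tends to $0$. Thus $v=0$, and $\theta$ is constant
$\mu$-a.e.

\emph{Case 3. $q_*\le q_0<1$.} Now
$m_0=\av{\rho q^2}=\av{\rho\bu}\times\av{\bu^\perp}$ is positive. In the notation
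of Lemma \ref{lem-super}, set
\[
A_\pm=\av{\rho\bu\times P_\kappa^\pm}=\av{\rho q^2He^{\pm\kappa\theta}},\qquad
B_\pm=\mp\av{P^\pm_\kappa\times\bu^\perp}=\av{q^2Je^{\pm\kappa\theta}}.
\]
By \eqref{tartar}, $m_0\av{P^\pm_\kappa}=A_\pm\av{\bu^\perp}\mp B_\pm\av{\rho\bu}$.
The relation for the pair $P^-_\kappa,P^+_\kappa$ becomes
\[
2m_0\av{q^2HJ}=A_+B_-+A_-B_+.
\]
The left-hand side is at most $e^{C\kappa}$, and $A_\pm\ge e^{-C\kappa}$. So
$B_\pm\le e^{C\kappa}$, and therefore $\theta$ is bounded on the support of $\mu$.

Let $w=\theta+\nu$. Denote by $w^+$ its essential supremum, and by $w^-$ its
essential infimum on $\{q<1\}$. Apply the identity
\[
(\mathbf a\times\mathbf b)\mathbf c
=(\mathbf a\times\mathbf c)\mathbf b-(\mathbf b\times\mathbf c)\mathbf a
\]
to $\av{\hat P_{\kappa+1}}$, $\av{\hat P_\kappa}$, $\av{P^+_\kappa}$, and use
\eqref{tartar} for each cross product. By Lemma \ref{lem-super}(a) and (b), the
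cross products on the right are at most $e^{o(\kappa)}$, and we get
\[
\av{\hat P_{\kappa+1}\times\hat P_\kappa}\,|\av{P_\kappa^+}|
\le e^{-\kappa w^-+o(\kappa)}.
\]
By Lemma \ref{lem-super}(c), the first factor is at least
$e^{-2\kappa w^--o(\kappa)}$. The second is at least
$cB_+\ge e^{\kappa w^+-o(\kappa)}$. Hence $w^+\le w^-$. This means that
$\theta+\nu$ is bounded a.e.\ by a constant, with equality a.e.\ on $\{q<1\}$. By
reflection, the same is true of $-\theta+\nu$. So $\theta$ and $q$ are constant on
$\{q<1\}$. Adding the two bounds shows that the line $q=1$ has no mass.
\end{proof}

Set $d(V)=\min\{1,|\zeta-\log q_\infty|\}$ on $\hat\V$. Call
$(Q,\partial_\theta Q)(V_\infty)\in\C^4$ the \emph{jet} of an entropy $Q$. Since
$\partial_\theta Q=-\alpha\bu+\beta\rho\bu^\perp$, the jet vanishes exactly when
$Q$, $\alpha$ and $\beta$ vanish at $V_\infty$. Let $\mathcal P$ be the space of
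real entropies in $\cE_0+\C^2$ with zero jet. They are continuous on $\hat\V$ and
satisfy $|P|\le C_Pd^2$.

\begin{proposition}\label{prop-coer}
There are finitely many $P_j,\tilde P_j\in\mathcal P$ and a constant $c_*>0$ such
that $G=\sum_jP_j\times\tilde P_j$ satisfies $e+G\ge c_*d^2$ on $\V$.
\end{proposition}

\begin{proof}
\textbf{1.} Extend the bounded function $\mathfrak e=e/d^2$ to $V_\infty$ and
$\infty$ by its lower limits. It is lower semicontinuous on $\hat\V$, and
$\mathfrak e(V_\infty)>0$ by \eqref{epos}. The functions $G/d^2$ form a linear
subspace of $C(\hat\V)$. If the proposition is false, then the minimax theorem
gives a probability measure $\hat\mu$ on $\hat\V$ with
\begin{equation}\label{dual}
\int\mathfrak e\,d\hat\mu\le0,\qquad
\int d^{-2}P\times\tilde P\,d\hat\mu=0\quad\text{for all }P,\tilde P\in\mathcal P.
\end{equation}
Let $\mu$ be the measure $d^{-2}\hat\mu$ on $\V\setminus\{V_\infty\}$. Fix a small
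closed disc $\cN$ around $V_\infty$, and let $\mu'$ be the restriction of $\mu$ to
$\V\setminus\cN$. The measure $\mu'$ is finite.

\textbf{2.} The data of \eqref{ode} at $q_\infty$ are arbitrary. So, for any
trigonometric polynomials $A,B$ with real frequencies, some element of $\cE$ equals
$A(\theta)\bu^\perp+B(\theta)\bu$ on the line $q=q_\infty$. In particular, every
jet occurs in $\cE$. A linear functional of the jet that vanishes on $\cE_0$
vanishes on $\cE$, by analyticity in $k$. Hence every jet occurs in $\cE_0$.

Choose four real elements of $\cE_0$ with independent jets. Let $\Pi Q$ be $Q$
minus the combination of them that has the same jet as $Q$. By \eqref{dual},
\begin{equation}\label{lin}
\int\Pi Q\times\Pi\tilde Q\,d\mu=0
\end{equation}
for $Q,\tilde Q\in\cE_0$. This is \eqref{rel} for the measure $\mu'$, with
\[
\mathcal B(Q,\tilde Q)=\int(Q\times\tilde Q-\Pi Q\times\Pi\tilde Q)\,d\mu'
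-\int_\cN\Pi Q\times\Pi\tilde Q\,d\mu.
\]
Moreover,
\begin{equation}\label{Bbound}
|\mathcal B(Q,\tilde Q)|\le C\|Q\|_*\|\tilde Q\|_{C^2(\cN)}
+C\|\tilde Q\|_*\|Q\|_{C^2(\cN)}.
\end{equation}
By Proposition \ref{prop-cont}, \eqref{lin} holds on $\cE$.

\textbf{3.} Take the constant vectors $(1,0)$ and $(0,1)$ in \eqref{lin}, and
compare with \eqref{dual} for the same pair $\Pi Q,\Pi\tilde Q\in\mathcal P$. The
two integrals differ by $\hat\mu(\{\infty\})$, so this mass is zero.

Next, take $Z_k$ and $\overline{Z_k}$. For $q_1<q_*$, Lemma \ref{lem-sub} and
\eqref{Bbound} give $\int_{q\le q_1}N_k^2\,d\mu\le Ck^6N_k(q_1)^2$. At points with
$q<q_1$, the ratio $N_k/N_k(q_1)$ grows exponentially in $k$. Hence
$\hat\mu(\{q<q_*\})=0$.

Now \eqref{epos} and \eqref{dual} show that $\hat\mu$ is carried by the states
$(2\pi j,q_\infty)$ with $j\in\mathbb Z\setminus\{0\}$. Take entropies that equal
$(1-\cos\kappa\theta)\bu$ and $(1-\cos\kappa\theta)\bu^\perp$ on the line
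$q=q_\infty$, with $\kappa$ irrational. Their jets vanish, so \eqref{lin} gives
$\int(1-\cos\kappa\theta)^2d\mu=0$. Thus $\hat\mu=0$, a contradiction.
\end{proof}

\section{Viscous problems in cut-off domains}\label{s4}

\subsection{Formulation of the viscous problem}
Extend $\theta_W$ to $\partial W$ as an odd function of $x_2$. By Gagliardo's trace
theorem, it is the trace of an odd function $\Theta\in W^{1,1}(\Om)$ with bounded
support. Choose smooth odd functions $\Theta_\eps\to\Theta$ in $W^{1,1}(\Om)$,
supported in a fixed disc $B_{R_0}\supset W$. We let the convergence be so slow
that $\eps\|\Theta_\eps\|_{C^1}^2\to0$ as $\eps\to0$. For $R>R_0$, set
$\Om_R=B_R\setminus W$. The function $S$ maps $(0,1]$ increasingly onto
$(-\infty,S(1)]$, so we may regard $q$ as a function of $S$.

\begin{problem}\label{visc}
Find $\theta,S\in H^1(\Om_R)$ such that the fields
$\bm_1=\bu^\perp+\eps\nabla\theta$ and $\bm_2=\rho\bu+\eps\nabla S$ satisfy, in the
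weak sense,
\[
\begin{cases}
\Div\bm_1=\Div\bm_2=0&\text{in }\Om_R,\\
\theta=\Theta_\eps,\quad\bm_2\cdot\bn=0&\text{on }\partial W,\\
\theta=S=0&\text{on }\partial B_R.
\end{cases}
\]
\end{problem}

\begin{lemma}\label{lem-visc}
Problem \ref{visc} has a solution with $\theta$ odd and $S$ even in $x_2$. It lies
in $W^{1,p}(\Om_R)$ for all $p<\infty$, and $0<q<1$ on $\overline{\Om_R}$.
\end{lemma}

\begin{proof}
Set $q=1$ for $S\ge S(1)$. Then $\bu$ and $\rho\bu$ are bounded continuous
functions of $(\theta,S)\in\R^2$. Freezing them gives two linear problems for the
Laplacian, whose solutions are bounded in $H^1$ and have the stated symmetry. The
Schauder fixed point theorem in $L^2$ gives a solution. The $W^{1,p}$ estimates for
the Laplacian give its regularity, and in particular $q>0$.

Set $r=S(1)-S$. Since $\rho=0$ where $r\le0$, testing the second equation with
$r_-$ gives $r\ge0$. We have $\rho\le r$, so
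$\Div(\eps\nabla r-r\mathbf b)=0$ with $|\mathbf b|\le1$, and the flux through
$\partial W$ is zero. Also $r>0$ on $\partial B_R$. Harnack's inequality
\cite[Theorem 8.20]{GT}, used near $\partial W$ after flattening and reflection,
gives $r>0$ on $\overline{\Om_R}$.
\end{proof}

For this solution $V^\eps=(\theta,q)$, define
\[
\cD^\eps=\eps(|\nabla\theta|^2+a|\nabla t|^2),\qquad
\cF^\eps=2\eps\nabla\rho\cdot\nabla\theta
=-2\eps\rho^2M^2\nabla t\cdot\nabla\theta.
\]
Then $|\cF^\eps|\le\sqrt a\,\cD^\eps$. For an entropy $Q$, set
$Q^\eps=Q(V^\eps)+\eps\alpha\nabla\theta+\eps\beta\nabla S$. We test the two
equations with $\eta\alpha$ and $\eta\beta$, and use
$\Div(Q-\alpha\bu^\perp-\beta\rho\bu)
=-\bu^\perp\cdot\nabla\alpha-\rho\bu\cdot\nabla\beta$. This gives
\begin{equation}\label{prod}
\Div Q^\eps=\eps\nabla\alpha\cdot\nabla\theta+\eps\nabla\beta\cdot\nabla S.
\end{equation}
If $Q$ has zero jet, the test function $\eta$ in \eqref{prod} only has to vanish
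near $\partial W$, and not on $\partial B_R$. By \eqref{EF} and \eqref{XY},
\begin{equation}\label{prods}
\Div E^\eps=-\cD^\eps,\qquad\Div F^\eps=\cF^\eps,\qquad
\Div Q_k^\eps=ke^{ik\theta}(iY\cD^\eps+X\cF^\eps).
\end{equation}
For $E$, we can also test with $\eta(\theta-\Theta_\eps)$ and $\eta t$. For every
$\eta\in W^{1,3}(\Om_R)$, we get
\begin{equation}\label{energy}
\int_{\Om_R}(\eta\cD^\eps-E^\eps\cdot\nabla\eta)
=\int_{\Om_R}\bm_1\cdot\nabla(\eta\Theta_\eps)
-\int_{\partial W}\eta(\bu-\bu_\infty)\cdot\bn.
\end{equation}
Taking $\eta=1$ gives, for small $\eps$,
\begin{equation}\label{diss}
\int_{\Om_R}\cD^\eps\le C,\qquad\text{with $C$ independent of $\eps$ and $R$.}
\end{equation}
For bounded $k\ge0$, Lemma \ref{lem-ent} shows that $Y$ and $\sqrt aX$ are
uniformly bounded. Hence
\begin{equation}\label{murat}
|\Div Q_k^\eps|\le Ck\cD^\eps,\qquad
\|Q_k^\eps-Q_k(V^\eps)\|_{L^2}\le C\sqrt\eps.
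\end{equation}

\subsection{The vanishing viscosity limit}
We use the div-curl lemma together with Murat's lemma \cite{Mu,T}, in the following
form. Let two sequences of plane vector fields converge weakly$*$ in $L^\infty$.
Suppose that the divergence of each is the sum of a bounded sequence in $L^1$ and a
sequence tending to $0$ in $H^{-1}$. Then their cross product converges weakly$*$
to the cross product of the limits.

\begin{lemma}\label{lem-comp}
Let $V^n$ be solutions from Lemma \ref{lem-visc} with $\eps_n\to0$, where $R_n$ is
constant or tends to $\infty$. Along a subsequence, the states $V^n$ converge a.e.\
in $\hat\V$, and the velocities $\bu^n$ converge a.e.
\end{lemma}

\begin{proof}
\textbf{1.} By \eqref{diss} and \eqref{murat}, the Young measures of $V^n$ on
$\hat\V$ satisfy \eqref{tartar} on $\cE_0$ at a.e.\ point. By Proposition
\ref{prop-dirac}, each is a point mass in $\V$ or at $\infty$. This proves the
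first statement. It remains to control the velocity where the angles diverge.

\textbf{2.} Let $\Sigma$ be the closure of
$\{(e^{i\theta/2^j})_{j\ge0}:\theta\in\R\}$ in the infinite torus. It is a compact
metrizable group. We write it additively and regard $\R$ as a subgroup. For dyadic
$k$, the character $e^{ik\vartheta}$ is defined on $\Sigma$. For
$\chi\in C_c^\infty(0,\infty)$, we have the bounded convergence
\begin{equation}\label{poisson}
\lim_{j\to\infty}2^{-j}\sum_{k\in2^{-j}\mathbb Z}\chi(k)e^{ik\vartheta}=
\begin{cases}\int\chi(k)e^{ik\vartheta}dk&\text{if }\vartheta\in\R,\\
0&\text{if }\vartheta\notin\R.\end{cases}
\end{equation}
Indeed, let $\theta_j\in(-2^j\pi,2^j\pi]$ represent $\vartheta$ modulo
$2^{j+1}\pi$. If $\vartheta\notin\R$, then $|\theta_j|\to\infty$, and Poisson
summation gives \eqref{poisson}.

\textbf{3.} For dyadic $k\ge0$, $Q_k$ is continuous on $\Sigma\times[0,1]$. At
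a.e.\ point, the Young measure $\mu$ of $V^n$ on this space satisfies
\eqref{tartar} for all these $Q_k$ and their conjugates. If $\mu$ is carried by
$\{q=0\}$, its image in the velocity plane is a point mass.

Otherwise, Lemma \ref{lem-pos} with $k_*=0$ gives
$\sum_j|\av{Q_{k+s_j}}|^2\ge c$ for dyadic $k\in[0,2r]$. Write each square as an
integral against $\mu\otimes\mu$, and average in $k$ as in \eqref{poisson}. It
follows that $\mu\otimes\mu$ gives positive mass to the pairs with
$\vartheta-\vartheta'\in\R$ and $q,q'>0$. So some set
$(\vartheta_0+\R)\times(0,1]$ has positive mass. We may choose $\vartheta_0$ with
$e^{i\vartheta_0}=1$, and identify this set with $\V$.

Now sum the relations \eqref{tartar} over both frequencies, with weights
$\chi(k)e^{-ik\vartheta_0}$ for $Q_k$ and the conjugate weights for
$\overline{Q_k}$. By \eqref{poisson}, the restriction of $\mu$ to this copy of $\V$
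satisfies \eqref{tartar} on $\cE_0$. By Proposition \ref{prop-dirac}, it is a unit
point mass. Thus the Young measures of $\bu^n$ are point masses.
\end{proof}

\begin{proposition}\label{prop-limit}
Fix $R>R_0$. Along a sequence $\eps\to0$, we have $V^\eps\to V$ and
$\bu^\eps\to\bu$ a.e.\ in $\Om_R$, and $\cD^\eps\rightharpoonup\cD$,
$\cF^\eps\rightharpoonup\cF$ as measures on $\overline{\Om_R}$. Here
$|\cF|\le C\cD$ and $\cD(\overline{\Om_R})\le C$. Furthermore, $\bu=\nabla\vp$ and
$\rho\bu^\perp=\nabla\psi$, where $\vp$ is even, $\min_{\partial W}\vp=0$, and
$\psi=0$ on $\partial W$. The following properties hold.
\begin{itemize}
\item[(a)] For $P\in\mathcal P$, the field $P(V)$, extended by zero outside $B_R$,
satisfies $|\Div P(V)|\le C_P\cD$ in $\Om$.
\item[(b)] For $\phi\in C^1(\R)$,
\begin{equation}\label{E1}
\int\phi(\vp)\,d\cD-\int\phi'(\vp)e\,dx
=2\int_\Gamma\phi(\vp)\,(q_\infty\,dx_2-\theta_W\,d\vp).
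\end{equation}
If $X<x_W$ and $\phi$ vanishes near the values of $\vp$ on the line $x_1=X$, then
the left-hand side, taken over $\{x_1<X\}$, is zero.
\item[(c)] There are functions $e_{12},e_{22}$ of the velocity, bounded by
$C|\bu-\bu_\infty|^2$, such that
\begin{equation}\label{E2}
\int(e\,\xi_{\vp\vp}+e_{12}\xi_{\vp\psi}+e_{22}\xi_{\psi\psi})\,dx
=\int\xi_\vp\,d\cD+\int\xi_\psi\,d\cF
\end{equation}
for every $\xi\in C^2(\R^2)$ that vanishes near $(\vp,\psi)(\partial W)$. The
derivatives of $\xi$ are evaluated at $(\vp,\psi)$.
\end{itemize}
All constants are independent of $R$.
\end{proposition}

\begin{proof}
\textbf{1.} The flux of $\bm_1$ through $\partial W$ is zero by symmetry, and that
of $\bm_2$ is zero by the boundary condition. So there are potentials with
$(\nabla\vp^\eps)^\perp=\bm_1$ and $\nabla\psi^\eps=\bm_2^\perp$. We normalize them
like $\vp$ and $\psi$. The functions $\eps\theta$ and $\eps S$ are bounded in
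$W^{1,4}$ by elliptic estimates, and they tend to $0$ in $H^1$ by \eqref{diss}. So
they tend to $0$ in $W^{1,3}$, and uniformly. By Lemma \ref{lem-comp},
$(\vp^\eps,\psi^\eps)\to(\vp,\psi)$ in $W^{1,3}$, and uniformly. Property (a)
follows from \eqref{prod} and \eqref{murat}.

\textbf{2.} We have
\[
E^\eps=\bu-\bu_\infty-t\bm_2-\theta\bm_1,\qquad
F^\eps=g\bm_1-\theta\bm_2-(\rho\bu-\rho_\infty\bu_\infty)^\perp.
\]
Also $\bm_1\cdot\nabla\vp^\eps=\bm_2\cdot\nabla\psi^\eps=0$, and
$\bm_1\cdot\nabla\psi^\eps=\bm_2\cdot\nabla\vp^\eps=:\mathcal J$. Evaluate the
derivatives of $\xi$ at $(\vp^\eps,\psi^\eps)$. In the expression
$E^\eps\cdot\nabla\xi_\vp-F^\eps\cdot\nabla\xi_\psi$, the terms with the factor
$\theta$ cancel. The coefficients of $\xi_{\vp\vp},\xi_{\vp\psi},\xi_{\psi\psi}$
are
\begin{align*}
e^\eps&=(\bu-\bu_\infty)\cdot\nabla\vp^\eps-t\mathcal J,\\
e_{12}^\eps&=(\bu-\bu_\infty)\cdot\nabla\psi^\eps
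+(\rho\bu-\rho_\infty\bu_\infty)^\perp\cdot\nabla\vp^\eps,\\
e_{22}^\eps&=(\rho\bu-\rho_\infty\bu_\infty)^\perp\cdot\nabla\psi^\eps-g\mathcal J.
\end{align*}
Note that
\[
|\mathcal J-\rho q^2|\le\sqrt a\,\big(2q\sqrt{\eps\cD^\eps}+\eps\cD^\eps\big),
\qquad \sqrt a\,(|t|+|g|)\le C(1+|\ell|)\le C(1+|S|).
\]
Since $q\ell$ is bounded and $\eps\|S\|_\infty\to0$, the three coefficients
converge in $L^1$ to
\[
e,\qquad e_{12}=q_\infty(\rho-\rho_\infty)u_2,\qquad
e_{22}=\rho\big(\rho_\infty\bu\cdot(\bu-\bu_\infty)-\sigma q^2\big).
\]
These are bounded and vanish to second order at $\bu_\infty$. As $E$ and $F$ have
zero jets, \eqref{prods} gives (c).

\textbf{3.} Take $\eta=\phi(\vp^\eps)$ in \eqref{energy}. Then
$\bm_1\cdot\nabla\eta=0$ and $E^\eps\cdot\nabla\eta=\phi'(\vp^\eps)e^\eps$. On
$\Gamma$, we have $\bu\cdot\bn=q\sin(\theta_W-\Theta_\eps)\to0$ in $L^1$. So the
right-hand side of \eqref{energy} tends to
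\[
\int\phi(\vp)(\nabla\vp)^\perp\cdot\nabla\Theta
+\int_{\partial W}\phi(\vp)\,\bu_\infty\cdot\bn.
\]
By the divergence theorem and symmetry, this is the right-hand side of \eqref{E1}.
For the second statement in (b), take $\eta=\phi(\vp^\eps)\mathbf 1_{\{x_1<X\}}$.
\end{proof}

\subsection{Estimates independent of the cut-off}
In this subsection, $(\bu,V)$ is the limit from Proposition \ref{prop-limit}, and
all constants are independent of $R$. We write $d=d(V)$ and $G=G(V)$. Passing to
the limit in Proposition \ref{prop-coer} and in $|\bu-\bu_\infty|\le Cd$, we have
\begin{equation}\label{coer}
e+G\ge c_*d^2,\qquad|\bu-\bu_\infty|\le Cd\qquad\text{a.e.\ in }\Om_R.
\end{equation}

\begin{lemma}\label{lem-dc}
Let $P,\tilde P$ be bounded vector fields on $\R^2$ with compact support, whose
divergences are measures of finite total variation $\|\cdot\|$. Then
\[
\Big|\int P\times\tilde P\Big|
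\le C(\|P\|_\infty\|P\|_1)^{1/2}\|\Div\tilde P\|
+C(\|\tilde P\|_\infty\|\tilde P\|_1)^{1/2}\|\Div P\|.
\]
\end{lemma}

\begin{proof}
By mollification, we may assume that the fields are smooth. Set
$\Psi=\Delta^{-1}\operatorname{curl}P$, and define $\tilde\Psi$ in the same way. By
Plancherel's theorem, the integral equals
$\pm\int(\Psi\Div\tilde P-\tilde\Psi\Div P)$. Finally,
$|\Psi(x)|\le C\int|x-y|^{-1}|P(y)|\,dy\le C(\|P\|_\infty\|P\|_1)^{1/2}$.
\end{proof}

\begin{lemma}\label{lem-growth}
For $r\ge1$, we have $\int_{\{\vp<r\}}d^2\,dx\le Cr$. Moreover,
\begin{equation}\label{sublin}
|\vp-q_\infty x_1|+|\psi-\rho_\infty q_\infty x_2|\le C(1+|x|)^{3/4}
\qquad\text{in }\Om_R.
\end{equation}
\end{lemma}

\begin{proof}
Set $A(r)=\int_{\{\vp<r\}}d^2$. Let $\eta$ be a nonincreasing smooth function that
equals $1$ on $(-\infty,r]$ and $0$ on $[2r,\infty)$, with $|\eta'|\le C/r$. We use
\eqref{E1} with $\phi(s)=\int_s^\infty\eta^2$ and obtain $\int\eta(\vp)^2e\le Cr$.
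By \eqref{coer},
\[
c_*A(r)\le Cr+\int\eta(\vp)^2G.
\]
Fix a smooth function $\chi_0$ that vanishes near $W$ and equals $1$ outside a
bounded set. Apply Lemma \ref{lem-dc} to the fields $\chi_0\eta(\vp)P_j(V)$ and
$\chi_0\eta(\vp)\tilde P_j(V)$. Their $L^1$ norms are at most $CA(2r)$. By
Proposition \ref{prop-limit}(a), their divergences have total variation at most
$C+CA(2r)/r$. With Young's inequality, we get
\[
A(r)\le C_1\big(r+A(2r)^{3/2}/r\big).
\]
The bound $A(r)\le2C_1r$ is trivial for large $r$, because $A\le\pi R^2$. If it
holds for $2r$ and $r\ge(4C_1)^3$, then the last inequality gives it for $r$. By
downward induction, it holds for all $r\ge(4C_1)^3$, and the first statement
follows.

Since $|\nabla\vp|\le1$, we deduce that
$\int_{B_r\cap\Om_R}|\bu-\bu_\infty|^2\le Cr$. So the gradients of the two
functions in \eqref{sublin} have $L^4$ norms at most $Cr^{1/4}$ on
$B_r\cap\Om_R$. We extend the functions into $W$ as Lipschitz functions, and
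Morrey's inequality gives \eqref{sublin}.
\end{proof}

\begin{lemma}\label{lem-ext}
There is $\delta_0\in(0,1)$ with the following property. Let $b\in C^2(\R)$,
$\tau=\vp+b(\psi)$ and $s_1\le\min_{\partial W}\tau$. Suppose that
$|b'|\le\delta_0$, and that
\[
(s_1-\tau)|b''(\psi)|\le\delta_0\qquad\text{a.e.\ in }\{\tau<s_1,\ V\neq V_\infty\}.
\]
Set $A(s)=\int_{\{\tau<s\}}d^2$. Then $V=V_\infty$ a.e.\ in
$\{\tau<s_1-CA(s_1)^{1/2}\}$.
\end{lemma}

\begin{proof}
Let $s+h\le s_1$. Take a nonincreasing smooth $\eta$ that equals $1$ on
$(-\infty,s]$ and is supported in $(-\infty,s+h)$, with $|\eta'|\le C/h$. Let $\Xi$
satisfy $\Xi''=\eta^2$ and vanish for large arguments. Then
$0\le-\Xi'(\tau)\le(s_1-\tau)_+\eta(\tau)^2$. We use \eqref{E2} with
$\xi=\Xi(\vp+b(\psi))$. The terms containing $e_{12}$ and $e_{22}$ are bounded by
$C\delta_0\eta^2d^2$, and $|\cF|\le C\cD$. For small $\delta_0$, \eqref{coer} gives
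\begin{equation}\label{cacc}
\frac12\int|\Xi'(\tau)|\,d\cD+\frac{c_*}2\int\eta(\tau)^2d^2
\le\int\eta(\tau)^2G.
\end{equation}
Now let $s+3h\le s_1$. Use \eqref{cacc} with $s+2h$ in place of $s$, together with
$|G|\le Cd^2$. This yields
\[
\cD(\{\tau\le s+h\})\le CA(s+3h)/h.
\]
Then use \eqref{cacc} with $s$ itself, and apply Lemma \ref{lem-dc} to
$\eta(\tau)P_j(V)$ and $\eta(\tau)\tilde P_j(V)$. These fields vanish near $W$. We
obtain
\[
A(s)\le CA(s+h)^{1/2}\Big(\cD(\{\tau\le s+h\})+\frac{A(s+h)}h\Big)
\le\frac{C_2}hA(s+3h)^{3/2}.
\]
Start from $s_1$ and take successive steps $3h_n=12C_2\,2^{-n}A(s_1)^{1/2}$,
$n\ge0$. By induction, the value of $A$ after $n$ steps is at most $4^{-n}A(s_1)$.
The steps add up to $24C_2A(s_1)^{1/2}$.
\end{proof}

\begin{proposition}\label{prop-wedge}
There are $\kappa_0,D_0>0$, independent of $R$, such that $V=V_\infty$ a.e.\ in
$\Om_R\setminus\Lambda_0$, where $\Lambda_0=\{x_1\ge\kappa_0|x_2|-D_0\}$.
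\end{proposition}

\begin{proof}
Lemmas \ref{lem-growth} and \ref{lem-ext}, with $b=0$ and $s_1=0$, give a constant
$D_1\ge1$ such that $V=V_\infty$ a.e.\ in $\{\vp<-D_1\}$. Next, for $r\ge D_1$ and
$|\psi_0|\ge12r/\delta_0$, take
\[
b(\psi)=\frac{\delta_0}4\sqrt{r^2+(\psi-\psi_0)^2},\qquad s_1=3r.
\]
Then $\tau\ge3r$ on $\partial W$ and $|b''|\le\delta_0/(4r)$. Also
$s_1-\tau\le4r$ a.e.\ where $V\neq V_\infty$. So Lemma \ref{lem-ext} applies, and
$A(s_1)\le Cr$ by Lemma \ref{lem-growth}. For $r$ larger than a fixed constant, we
conclude that $V=V_\infty$ a.e.\ in the open set $\{\tau<2r\}$. This set contains
$\{\vp\le r,\ \psi=\psi_0\}$.

Varying $r$ and $\psi_0$, we find that $c|\psi|\le\vp+C$ a.e.\ in
$\{V\ne V_\infty\}$. By \eqref{sublin}, there is $\kappa_0>0$ such that, on this
set,
\[
2\kappa_0|x_2|-x_1\le C(1+|x|)^{3/4}.
\]
Outside $\Lambda_0$, the left-hand side is at least $c(D_0+|x|)$, with $c$
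independent of $D_0$. So it suffices to take $D_0$ large.
\end{proof}

\section{The problem in $\R^2\setminus W$ (Proof of Theorem \ref{main}(a))}\label{s5}

The proof is divided into three steps.

\textbf{1.} For each integer $n>R_0$, let $(\bu_n,V_n,\vp_n)$ be given by
Proposition \ref{prop-limit} with $R=n$. Choose $\eps_n\le1/n$ so that the viscous
solution $(\bu^n,V^n)$ in $\Om_n$ satisfies
\[
\|\bu^n-\bu_n\|_{L^1(\Om_n)}+\|d(V^n)-d(V_n)\|_{L^1(\Om_n)}\le1/n.
\]
By Lemma \ref{lem-comp}, along a subsequence, $V^n\to V$ and $\bu^n\to\bu$ a.e.\ in
$\Om$. Hence $\bu_n\to\bu$ in $L^1_{\rm loc}$, and the potentials and stream
functions converge locally uniformly to limits $\vp$ and $\psi$. So $\bu$ is a weak
solution, $\vp$ is even, and $\min_{\partial W}\vp=0$.

By Proposition \ref{prop-wedge}, $V=V_\infty$ and $\bu=\bu_\infty$ a.e.\ outside
$\Lambda_0$. This is (i). The set $\Lambda_0\cap\{x_1<r\}$ lies in $B_{Cr}$, so
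Lemma \ref{lem-growth} gives (ii). By \eqref{sublin}, we also have
\begin{equation}\label{proper}
\vp_n\ge c|x|-C\ \text{ in }\Lambda_0\cap\Om_n,\qquad
\vp\ge c|x|-C\ \text{ in }\Lambda_0\cap\Om.
\end{equation}

\textbf{2.} We verify Definition \ref{def-ent}(i). By \eqref{diss} and
\eqref{murat}, the divergence of $T\int_0^{1/T}Q_k(V)\,dk$ has total variation at
most $C/T$ in $\Om$. As $T\to\infty$, this field converges boundedly to
$\mathbf 1_{\{V\ne\infty\}}(\bu^\perp+i\rho\bu)$. Therefore
\[
\Div(\mathbf 1_{\{V=\infty\}}\rho\bu)=0\qquad\text{in }\Om.
\]
The field here vanishes outside $\Lambda_0$. Test the equation with
$\phi(\vp)b(\psi)$, where $\phi$ is nonincreasing and vanishes for large arguments,
and $b\ge0$ vanishes near $0$. This is allowed by \eqref{proper}, and it gives
\[
\int_{\{V=\infty\}}\rho q^2\phi'(\vp)b(\psi)\,dx=0.
\]
Also $\rho q=|\nabla\psi|=0$ a.e.\ on $\{\psi=0\}$. Hence $\rho q=0$ a.e.\ on
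$\{V=\infty\}$, as required.

\textbf{3.} We verify Definition \ref{def-ent}(ii). For the entropy $Q_k$ with
$0\le k\le1$, Lemma \ref{lem-ent} and \eqref{abound} give $Y=q^k+O(k)$ and
$\sqrt a(X-q^k)=O(k)$, uniformly in $q$. Near $q=1$, the second bound follows from
$X_t=kY$. By \eqref{prods},
\[
\Div E_L^\eps=-(\re f_L)\cD^\eps-(\im f_L)\cF^\eps+O(e^{-L})\cD^\eps,\qquad
f_L=\frac1L\int_{e^{-2L}}^{e^{-L}}e^{k\zeta}\frac{dk}k.
\]
Split the last integral at $k=1/|\zeta|$. For smaller $k$, we have
$e^{k\zeta}=1+O(k|\zeta|)$, so this part is a nonnegative number plus $O(1)$. The
other part is $O(1)$, by an integration by parts and $\re\zeta\le0$. Thus
$\re f_L\ge-C/L$ and $|\im f_L|\le C/L$. It follows that
$\Div E_L^\eps\le C\cD^\eps/L$. By \eqref{diss} and \eqref{murat}, $\Div E_L(V)$ is
a finite measure whose positive part has mass at most $C/L$. The proof of Theorem
\ref{main}(a) is completed.\qed

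\section{Detachment of the front (Proof of Theorem \ref{main}(b))}\label{s6}

Let $\bu$ be the solution constructed in Section \ref{s5}. We prove (iii), (iv) and
(v) in turn.

\begin{proof}[Proof of \emph{(iii)}]
The upper bound follows from (i). For the lower bound, let $X\le x_W$ be such that
$\bu=\bu_\infty$ a.e.\ in $\{x_1<X\}$. The mass flux $\rho q$ is largest at $q_*$,
so $\psi$ has Lipschitz constant at most $\rho(q_*)q_*$ on $\R^2$. It vanishes on
the disc of radius $r_W$ from Definition \ref{def-body}. On the line $x_1=X$, it is
affine with slope $\rho_\infty q_\infty$. For $h>0$, consider the two points of
this line whose height differs by $h$ from that of the center of the disc. At one
of them, $|\psi|\ge\rho_\infty q_\infty h$. Therefore
\[
mh\le\sqrt{(x_W-X+r_W)^2+h^2}-r_W.
\]
The choice $h=mr_W/(1-m^2)$ gives $x_W-X+r_W\ge r_W/\sqrt{1-m^2}$. In particular,
$X=x_W$ is impossible, so $X_0<x_W$, and we may take $X=X_0$.
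\end{proof}

\begin{proof}[Proof of \emph{(iv)}]
Suppose that there is no such point. By (i) and compactness, there are
$h\in(0,d_0)$ and $q_1>q_\flat$ such that $u_1\ge q_1$ a.e.\ in $\{x_1<X_0+h\}$.
Let $s_0$ be the constant value of $\vp$ on the line $x_1=X_0$. Then
$\vp\ge s_0+q_1h$ on the line $x_1=X_0+h$. The functions $\vp_n$ converge locally
uniformly, and they are constant on the two parts of this line outside
$\Lambda_0$. So $\vp_n\ge s_0+3q_1h/4$ on this line for large $n$.

Choose $\phi\in C^1(\R)$ with $\phi'<0$ on $(-\infty,s_0+q_1h/2)$ and $\phi=0$
elsewhere. The second statement of Proposition \ref{prop-limit}(b) gives
\[
\int_{\{x_1<X_0+h\}}|\phi'(\vp_n)|\,e(\bu_n)\,dx\le0.
\]
By Proposition \ref{prop-wedge} and \eqref{proper}, the integrands are supported in
a fixed bounded set. So the same inequality holds for $\bu$. By \eqref{epos},
$\bu=\bu_\infty$ a.e.\ in the part of $\{x_1<X_0+h\}$ where $\phi'(\vp)\neq0$.
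Since $u_1\le1$, this part contains $\{x_1<X_0+q_1h/2\}$. This contradicts the
definition of $X_0$.
\end{proof}

\begin{proof}[Proof of \emph{(v)}]
Suppose that $q\ge q_1>q_\flat$ a.e.\ in $\Om$. Then $e\ge0$ and
$qf(q)\ge q_1q_\infty$.

\textbf{1.} Let $\phi\in C^1(\R)$ be nonincreasing and vanish for large arguments,
and set $\Phi(s)=\int_s^\infty\phi$. Since $\theta_W$ is $C^1$ and runs from
$\pi/2$ to $-\pi/2$, an integration by parts gives
\[
-\int_\Gamma\phi(\vp_n)\theta_W\,d\vp_n=\int_\Gamma\theta_W\,d\Phi(\vp_n)
\le C\int_\Gamma\Phi(\vp_n).
\]
Here the two endpoint terms are nonpositive. We pass to the limit in \eqref{E1} as
in the previous proof, and then let $\phi$ tend to $(s-\cdot)_+$. With
$v=(s-\vp)_+$, we obtain
\begin{equation}\label{wall}
\int_{\{\vp<s\}}e\,dx\le\int_{\partial W}v\,\bu_\infty\cdot\bn
+C\int_{\partial W}v^2.
\end{equation}

\textbf{2.} For $s=0$, the right-hand side of \eqref{wall} is zero. So
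$\bu=\bu_\infty$ a.e.\ in the open set $\{\vp<0\}$. On a component of this set, we
have $\vp=q_\infty(x_1-X)$ for some $X$, and $\vp=0$ on the boundary of the
component. So the component is the whole half-plane $\{x_1<X\}$. Hence
$\{\vp<0\}\subset\{x_1<X_0\}$, and this set has distance at least $d_0>0$ from $W$.

\textbf{3.} For small $s>0$, set
\[
N=\frac{q_1q_\infty}{2s},\qquad\varpi=e^{-N\operatorname{dist}(x,W)},\qquad
I=\int_{\{0\le\vp<s\}}\varpi\,dx.
\]
By Step 2, the set $\{\vp<0\}$ contributes only $O(e^{-c/s})$ to the integrals
below that have the factor $\varpi$. The divergence theorem for
$\varpi v\bu_\infty$ gives
\[
\int_{\partial W}v\,\bu_\infty\cdot\bn
\le-\int_{\{\vp<s\}}\varpi\,\bu\cdot\bu_\infty+NsI+Ce^{-c/s}.
\]
The trace inequality in $W^{1,1}$, applied to $\varpi v^2$, gives
$\int_{\partial W}v^2\le CsI+Ce^{-c/s}$. Finally,
\[
e+\varpi\,\bu\cdot\bu_\infty=(1-\varpi)e+\varpi qf(q)\ge q_1q_\infty\varpi.
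\]
We substitute these three estimates into \eqref{wall} and obtain $I\le Ce^{-c/s}$
for small $s$.

On the other hand, $\vp$ is Lipschitz and vanishes at some point of $\partial W$.
In the part of $\Om$ within distance $cs$ of this point, we have $0\le\vp<s$ and
$\varpi\ge c$. So $I\ge cs^2$, which is a contradiction for small $s$. The proof of
Theorem \ref{main} is completed.
\end{proof}

\end{document}
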